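\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=30mm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\| #1 \|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Positivity for the two-dimensional thin-film equation\\ with a suitably degenerate mobility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In one space dimension a sufficiently degenerate mobility keeps solutions of the thin-film equation strictly positive. On a two-dimensional substrate the energy does not control the minimum of the film, and no mobility was known to have this property. We prove that such mobilities exist. Any of the usual lubrication mobilities can be lowered below an arbitrarily small height so that every smooth positive initial datum gives a global, smooth and positive solution. There is no smallness or symmetry assumption, and no repulsive potential is needed. The same construction separates solutions of the degenerate Cahn--Hilliard equation from the pure phases. The main tool is an asymptotic maximum principle for non-degenerate approximations. The case of a pure power law remains open.
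\end{abstract}

\noindent \textbf{Key words. } Thin-film equation, Cahn--Hilliard equation, degenerate mobility, positivity, film rupture, Bernis inequality \\

\noindent \textbf{AMS subject classification. } 35K65, 35K35, 35B09, 35B45, 76A20

\section{Introduction}

The height $u$ of a viscous film driven by surface tension is described, in the lubrication approximation, by
\begin{align}\label{eq}
\pd_t u = \dv \big( m(u) \nabla p \big), \qquad p = -\Delta u + \Psi'(u).
\end{align}
The mobility is $m(u)=u^3$ for a no-slip condition and $m(u)=u^3+\beta u^2$ for Navier slip, and the potential $\Psi$ accounts for intermolecular forces \cite{ODB}. The choice $\Psi=0$ gives the thin-film equation. If instead $u$ takes values in $(-1,1)$ and $m$ vanishes at $\pm1$, then \eqref{eq} is the Cahn--Hilliard equation with degenerate mobility \cite{EG}. Neither equation has a maximum principle. A basic question is therefore whether the degeneracy of $m$ prevents a solution from reaching the values at which $m$ vanishes. If it does, the equation stays uniformly parabolic, and the problem is globally well posed in the classical sense.

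In one dimension much is known for $m(u)=u^n$ and $\Psi=0$. Bernis and Friedman \cite{BF} combined the energy $\frac12\int|\nabla u|^2$ with the entropy $\int G(u)$, where $G''=1/m$, and proved positivity for $n\ge4$. Their result also provides the smooth positive approximations on which much of the theory of weak solutions rests. The threshold was lowered to $7/2$ in \cite{BBD,BBDK}, and recently to $87/38$ by Hilder and Jansen \cite{HJ1}, who also proved that rupture occurs for $0<n<1$ \cite{HJ2}. All of these positivity proofs use a dissipated functional that controls a H\"older norm.

This argument breaks down on a two-dimensional substrate, which is the physical case. Points have zero capacity in the plane. Hence, however degenerate $m$ is, a narrow logarithmic spike can bring the minimum arbitrarily close to zero at an arbitrarily small cost in energy and entropy. Nonnegative weak solutions were constructed in \cite{EG,Gr95,DGG}, and \cite{DGG,BDGG} contain positivity results that hold almost everywhere or at almost every time. H\"older continuity was obtained only recently by Cornalba, Fischer and Maringov\'a Kokavcov\'a \cite{CFM}, and Giacomelli, Gr\"un and Utley \cite{GGU} extended it to all $n\in(\frac12,3)$. In that range the entropies are too weak to exclude rupture. Separation at all times has been proved with the help of a singular potential, combined either with a viscous term \cite{SZ} or with a non-degenerate mobility \cite{CGGG}. To our knowledge there was no example of a mobility for which the two-dimensional thin-film equation preserves positivity for all data.

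Our main result, Theorem~\ref{thm:1}, provides such mobilities. Given a reference mobility such as $m_0(u)=u^3$ and any $a>0$, we find a smooth nondecreasing $m$ with $0<m\le m_0$ and $m=m_0$ on $[a,\infty)$ for which no smooth positive solution ruptures. One mobility works for all data and all times, and for $\Psi=0$ the film converges exponentially to its mean. Since $a$ is arbitrary, this gives a two-dimensional counterpart of the positive classical approximations of \cite{BF}. The proof uses no repulsion from $\Psi$. It therefore also covers attractive van der Waals forces, and the Cahn--Hilliard equation with a polynomial or double obstacle potential.

The second result, Theorem~\ref{thm:2}, is the mechanism behind the first. Suppose that the mobility drops quadratically to a small constant $\delta$ as $u$ decreases to a level $b$, and equals $\delta$ below $b$. It is classical that the negative part of $u-b$ then tends to zero in $L^2$ as $\delta\to0$ \cite{EG}. We show that it tends to zero \emph{uniformly}. Below the level $b$, and in the slow time $\delta t$, the solution satisfies an equation with constant leading coefficient. We prove an energy equality for the limit $\delta\to0$ and deduce that the third derivatives tend to zero in $L^2$ with respect to the slow time. A scale-invariant estimate, special to two dimensions, converts this into a pointwise bound. The mobility of Theorem~\ref{thm:1} consists of a sequence of such drops.

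We stress that we do not settle the positivity problem for the power laws $m(u)=u^n$ in two dimensions. The depths of the drops come from a compactness argument, and we have no lower bound for $m$ near zero.

Sec.~\ref{sec:deg} contains the assumptions and the main theorem. The asymptotic maximum principle is stated and proved in Sec.~\ref{sec:nondeg}, and the mobility is constructed in Sec.~\ref{sec:constr}.

\paragraph{Notation.} We work on the torus $\Omega=\R^2/2\pi\mathbb{Z}^2$ and set $Q=\Omega\times(0,T)$. The norm of $L^q(\Omega)$ is $\norm{\cdot}_q$, and $\norm{\cdot}=\norm{\cdot}_2$. Fourier coefficients are written $\hat f_k$. We fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. The following Gagliardo--Nirenberg and Agmon inequalities hold for $z\in H^3(\Omega)$:
\begin{equation}\label{GN}
\begin{gathered}
\norm{\nabla z}_4^2\le C\norm{\nabla z}\,\norm{\Delta z},\qquad
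\norm{\nabla z}_\infty^2+\norm{\Delta z}^2\le C\norm{\nabla z}\,\norm{\nabla\Delta z},\\
\norm{\nabla z}_6^3\le C\norm{\nabla z}^2\norm{\nabla\Delta z},\qquad
\norm{D^2z}_3^3\le C\norm{\nabla z}\,\norm{\nabla\Delta z}^2 .
\end{gathered}
\end{equation}

\section{The degenerate problem}\label{sec:deg}

The interval $I$ of admissible values, the reference mobility $m_0$ and the potential $\Psi$ are required to satisfy one of two sets of conditions.
\begin{enumerate}[label=$(\mathrm{A\arabic*})$, ref=$\mathrm{A\arabic*}$]
\item\label{A1} (Thin films.) $I=(0,\infty)$, $m_0,\Psi\in C^\infty(I)$ and $m_0>0$. There are $n\ge2$ and $c,C>0$ such that for $s\ge1$
\[
cs^n\le m_0(s)\le Cs^n,\quad |m_0'(s)|\le Cs^{n-1},\quad m_0(s)\big(\Psi''(s)^2+\Psi'''(s)^2\big)\le C .
\]
\item\label{A2} (Phase separation.) $I=(-1,1)$, $m_0,\Psi\in C^\infty(I)$ and $m_0>0$.
\end{enumerate}
For $a>0$ let $I_a:=\{s\in I:\dist(s,\pd I)>a\}$.

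\begin{remark}
Nothing is assumed about $m_0$ or $\Psi$ near $\pd I$. Condition \eqref{A1} includes $m_0=s^n$ with $n\ge2$ and $\Psi=0$. It also includes $m_0=s^3+\beta s^2$, $\beta\ge0$, with $\Psi=0$ or $\Psi=-s^{-2}$. Condition \eqref{A2} includes $m_0=(1-s^2)^n$ with $\Psi=\frac12(1-s^2)$, which is the double obstacle potential restricted to $I$.
\end{remark}

\begin{thm}\label{thm:1}
Assume \eqref{A1} or \eqref{A2}, and let $a\in(0,\frac12)$. There exists $m\in C^\infty(I)$ with
\[
0<m\le m_0\ \text{ in } I,\qquad m=m_0\ \text{ in } I_a,
\]
and with the following property. For every $u_0\in C^\infty(\Omega)$ with values in $I$, equation \eqref{eq} has a unique solution $u\in C^\infty(\Omega\times[0,\infty))$ with values in $I$ and $u(0)=u_0$.

Under \eqref{A1} we have in addition:
\begin{enumerate}[label=$(\roman*)$]
\item if $m_0$ is nondecreasing, then $m$ can be chosen nondecreasing;
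\item if $\Psi=0$, then $\inf_{\Omega\times[0,\infty)}u>0$, and $u(t)$ converges exponentially in $H^2(\Omega)$ to the mean value of $u_0$.
\end{enumerate}
\end{thm}

The proof is given in Sec.~\ref{sec:constr}. It relies on the analysis of a single drop of the mobility, to which we now turn.

\section{The non-degenerate problem}\label{sec:nondeg}

Writing $\psi$ in place of $\Psi''$, we study
\begin{align}\label{eqd}
\pd_t u_\delta+\dv\big(m_\delta(u_\delta)\nabla\Delta u_\delta\big)=\dv\big(m_\delta(u_\delta)\psi(u_\delta)\nabla u_\delta\big),\qquad u_\delta(0)=u_0,
\end{align}
for small $\delta>0$, under these hypotheses.
\begin{enumerate}[label=$(\mathrm{B\arabic*})$, ref=$\mathrm{B\arabic*}$]
\item\label{B1} Either $J=(b,\infty)$ and $\varrho(s)=s-b$, or $J=(-\ell,\ell)$ and $\varrho(s)=\ell^2-s^2$. The function $\mu\in C^0(\R)$ vanishes outside $J$ and is smooth in $J$. It satisfies $\mu\ge c\varrho^2$ in $J$ and $\mu\le C\varrho^2$ near $\pd J$. If $J$ is unbounded, there is $n\ge2$ such that $cs^n\le\mu\le Cs^n$ and $|\mu'|\le Cs^{n-1}$ for large $s$. If $J$ is bounded, we put $n=0$.
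\item\label{B2} $m_\delta\in C^\infty(\R)$, $m_\delta\ge\delta$ in $\R$, $m_\delta=\delta$ outside $J$, and $m_\delta\to\mu$ uniformly as $\delta\to0$. If $J$ is unbounded, $m_\delta=\mu$ for large $s$.
\item\label{B3} $\psi\in C^\infty(\R)$, and $(1+\mu)(\psi^2+\psi'^2)$ is bounded.
\item\label{B4} $\KK\subset C^\infty(\Omega)$ is bounded in $H^2(\Omega)$, and its elements take values in a fixed compact subset of $J$.
\end{enumerate}

\begin{thm}\label{thm:2}
Assume \eqref{B1}--\eqref{B4}. For every $u_0\in\KK$, problem \eqref{eqd} has a unique global smooth solution, and for every $T>0$
\[
\lim_{\delta\to0}\ \sup_{u_0\in\KK}\ \sup_{Q}\ \dist(u_\delta,J)=0 .
\]
\end{thm}

Global existence for fixed $\delta$ is deferred to Sec.~\ref{sec:exist}. To prove the limit, take any sequence $\delta\to0$ and any data $u_{0,\delta}\in\KK$. It suffices to show that $\sup_Q\dist(u_\delta,J)\to0$ along a subsequence. We pass to subsequences without relabelling, and may assume that $u_{0,\delta}\to u_0$ in $H^1(\Omega)$. Until Sec.~\ref{sec:exist}, constants do not depend on $\delta$.

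\subsection{Uniform estimates}

Set
\[
j_\delta:=\sqrt{m_\delta(u_\delta)}\,\nabla\Delta u_\delta,\qquad g_\delta:=\sqrt{m_\delta(u_\delta)}\,\psi(u_\delta)\nabla u_\delta .
\]
Then \eqref{eqd} reads $\pd_tu_\delta+\dv\big(\sqrt{m_\delta(u_\delta)}(j_\delta-g_\delta)\big)=0$, and $|g_\delta|\le C|\nabla u_\delta|$ by \eqref{B3}.

\paragraph{First estimate.} Multiplication by $-\Delta u_\delta$ gives
\begin{align}\label{energyd}
\frac12\frac{d}{dt}\norm{\nabla u_\delta}^2+\norm{j_\delta}^2=\int_\Omega j_\delta\cdot g_\delta .
\end{align}
The mean of $u_\delta$ is conserved, so Gronwall's lemma yields
\begin{align}\label{est1}
\norm{u_\delta}_{L^\infty(0,T;H^1)}+\norm{j_\delta}_{L^2(Q)}\le C .
\end{align}
Hence $m_\delta(u_\delta)$ is bounded in $L^\infty(0,T;L^q)$ for all $q<\infty$, and $\pd_tu_\delta$ is bounded in $L^2(0,T;W^{-1,3/2})$.

\paragraph{Second estimate.} This is the entropy estimate of \cite{BF,EG}. Fix $s_0\in J$ and define $G_\delta$ by $G_\delta''=1/m_\delta$ and $G_\delta(s_0)=G_\delta'(s_0)=0$. Multiplication by $G_\delta'(u_\delta)$ gives
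\begin{align}\label{entropy}
\frac{d}{dt}\int_\Omega G_\delta(u_\delta)+\norm{\Delta u_\delta}^2=-\int_\Omega\psi(u_\delta)|\nabla u_\delta|^2 .
\end{align}
The initial entropies are bounded by \eqref{B2} and \eqref{B4}, and $G_\delta(s)\ge\dist(s,J)^2/(2\delta)$. Therefore
\begin{align}\label{est2}
\norm{u_\delta}_{L^2(0,T;H^2)}\le C,\qquad \sup_{t\le T}\norm{\dist(u_\delta(t),J)}^2\le C\delta .
\end{align}

\subsection{Passing to the limit}

By \eqref{est1}, \eqref{est2} and the Aubin--Lions lemma there are $u\in L^\infty(0,T;H^1)$, with values in $\overline J$, and $j\in L^2(Q)$ such that
\begin{gather*}
u_\delta\to u\ \text{ in } C^0([0,T];L^2)\cap L^2(0,T;H^1)\text{ and a.e.\ in } Q,\\
u_\delta\rightharpoonup u\ \text{ in } L^2(0,T;H^2),\qquad j_\delta\rightharpoonup j\ \text{ in } L^2(Q).
\end{gather*}
Moreover $\sqrt{m_\delta(u_\delta)}\to\sqrt{\mu(u)}$ and $g_\delta\to g:=\sqrt{\mu(u)}\,\psi(u)\nabla u$ in $L^2(Q)$. Let
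\[
P:=\{(x,t)\in Q: u(x,t)\in J\}.
\]
For a.e.\ $t$ the function $u(t)\in H^2(\Omega)$ is continuous, so the slice $P_t$ is open. For $\chi\in C_c^\infty(J)$ we can pass to the limit, in the sense of distributions, in
\[
\chi(u_\delta)\,m_\delta(u_\delta)^{-1/2}j_\delta=\nabla\big(\chi(u_\delta)\Delta u_\delta\big)-\chi'(u_\delta)\Delta u_\delta\nabla u_\delta ,
\]
because each term is a product of a weakly and a strongly convergent factor in $L^2(Q)$. Using countably many $\chi$ whose sets $\{\chi=1\}$ exhaust $J$, we find for a.e.\ $t$
\begin{align}\label{ident}
u(t)\in H^3_{\rm loc}(P_t),\qquad j(t)=\sqrt{\mu(u(t))}\,\nabla\Delta u(t)\ \text{ in } P_t .
\end{align}

We need a version of the inequalities of Bernis \cite{Bernis} and Gr\"un \cite{Gr01} (see also \cite{GGU}) for functions that may touch $\pd J$. The integrations by parts are the usual ones. The additional point is that $H^2$ regularity rules out a contribution from the boundary of the set $\{v\in J\}$.

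\begin{lem}\label{lem:bernis}
Let $v\in H^2(\Omega)$ take values in $\overline J$, let $U=\{v\in J\}$, and suppose that $v\in H^3_{\rm loc}(U)$. Then, with $C$ depending only on $J$,
\[
\int_U|\nabla v|^2|D^2v|^2+\varrho(v)^{-2}|\nabla v|^6\le C\int_U\varrho(v)^2|\nabla\Delta v|^2 .
\]
\end{lem}

\begin{proof}
We may assume that the right-hand side is finite. Write $\varrho$ for $\varrho(v)$, and for $\gamma\in(0,\frac12]$ set
\[
X=\int_U\varrho^\gamma|\nabla v|^2|D^2v|^2,\qquad Y=\int_U\varrho^{\gamma-2}|\nabla v|^6,\qquad \mathcal D=\int_U\varrho^{\gamma+2}|\nabla\Delta v|^2 .
\]
We first show that $Y<\infty$. For $0\le h\in H^2(\Omega)$ and $\sigma>0$,
\[
\int_\Omega\frac{|\nabla h|^4}{(h+\sigma)^2}=\int_\Omega\frac{\dv(|\nabla h|^2\nabla h)}{h+\sigma}\le C\Big(\int_\Omega\frac{|\nabla h|^4}{(h+\sigma)^2}\Big)^{1/2}\norm{D^2h},
\]
which is the inequality of Lions and Villani \cite{LV}. Taking $h=v-b$ or $h=\ell\pm v$ and letting $\sigma\to0$ gives $\varrho^{-2}|\nabla v|^4\in L^1(U)$. Now
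\[
\varrho^{\gamma-2}|\nabla v|^6=(\varrho^{-2}|\nabla v|^4)^{1-\gamma/2}|\nabla v|^{2+2\gamma},
\]
and $\nabla v\in L^q$ for all $q<\infty$. So $Y<\infty$ by H\"older's inequality. In particular, the part $Y_\sigma$ of $Y$ coming from $\{\sigma\le\varrho\le2\sigma\}$ tends to zero with $\sigma$.

Let $\theta(s)=\varrho(s)^\gamma\zeta(\varrho(s)/\sigma)^2$ in $J$, extended by zero. Then $\theta(v)$ has compact support in $U$, and
\[
|\theta'|\le C\theta^{1/2}\varrho^{\gamma/2-1}\big(\gamma+\one_{\{\sigma\le\varrho\le2\sigma\}}\big).
\]
An integration by parts shows that
\[
\int_U\theta\big(|\nabla v|^2|D^2v|^2+2|D^2v\nabla v|^2\big)=-\int_U\theta|\nabla v|^2\nabla v\cdot\nabla\Delta v-\int_U\theta'|\nabla v|^2\,\nabla v\cdot D^2v\nabla v .
\]
Thus the finite number $X_\sigma=\int_U\theta|\nabla v|^2|D^2v|^2$ satisfies
\[
X_\sigma\le(\mathcal DY)^{1/2}+CX_\sigma^{1/2}\big(\gamma Y^{1/2}+Y_\sigma^{1/2}\big).
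\]
We use Young's inequality and let $\sigma\to0$ to obtain
\begin{align}\label{XY}
X\le2(\mathcal DY)^{1/2}+C\gamma^2Y<\infty .
\end{align}

Next let $H$ be the primitive of $\varrho^{\gamma-2}$ in $J$ that vanishes at $+\infty$ if $J$ is unbounded, and at $0$ otherwise. Then $|H|\le C\varrho^{\gamma-1}$, uniformly in $\gamma$. The divergence of $\zeta(\varrho/\sigma)H(v)|\nabla v|^4\nabla v$ has integral zero, and so
\[
\int_U\zeta(\varrho/\sigma)\varrho^{\gamma-2}|\nabla v|^6\le C\int_U\varrho^{\gamma-1}|\nabla v|^4|D^2v|+CY_\sigma\le C(XY)^{1/2}+CY_\sigma .
\]
Hence $Y\le CX$. Together with \eqref{XY} this gives $X+Y\le C\mathcal D$ for all small $\gamma$, with $C$ independent of $\gamma$. Since $\varrho(v)$ is bounded, we conclude by letting $\gamma\to0$, using Fatou's lemma on the left and dominated convergence on the right.
\end{proof}

By \eqref{ident}, the bound $\mu\ge c\varrho^2$ and Lemma~\ref{lem:bernis},
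\begin{align}\label{B}
B:=\one_P\big(|\nabla u|^2|D^2u|^2+\varrho(u)^{-2}|\nabla u|^6\big)\in L^1(Q).
\end{align}

\subsection{Energy equality}

We claim that
\begin{align}\label{energy}
\frac12\norm{\nabla u(T)}^2+\int_P|j|^2=\frac12\norm{\nabla u_0}^2+\int_Pj\cdot g .
\end{align}
For small $\sigma>0$ let $\Theta$ be a primitive of $\zeta(\varrho/\sigma)$ on $\R$, and set
\[
w=\Theta(u),\qquad A_\sigma=\{\sigma\le\varrho(u)\le2\sigma\}\subset P .
\]
The functions $\Theta''(u)$ and $\Theta'''(u)$ vanish outside $A_\sigma$. On $A_\sigma$ we have $\sigma|\Theta''(u)|+\sigma^2|\Theta'''(u)|\le C$ and $c\sigma\le\sqrt{\mu(u)}\le C\sigma$. For a.e.\ $t$ the function $w(t)$ is locally constant near $\Omega\setminus P_t$. It therefore lies in $H^3(\Omega)$, and
\begin{align}\label{R}
\nabla\Delta w=\Theta'(u)\nabla\Delta u+R,\qquad \sqrt{\mu(u)}\,|R|\le C\one_{A_\sigma}B^{1/2},
\end{align}
where $R=\Theta''(u)(\Delta u\nabla u+2D^2u\nabla u)+\Theta'''(u)|\nabla u|^2\nabla u$.

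We multiply \eqref{eqd} by $\Theta'(u_\delta)$ and pass to the limit. This is allowed because $\Theta'(u_\delta)\sqrt{m_\delta(u_\delta)}$ and $\Theta''(u_\delta)\sqrt{m_\delta(u_\delta)}\nabla u_\delta$ converge strongly in $L^2(Q)$. The result is $\pd_tw=-\dv F+f$ with
\[
F=\Theta'(u)\sqrt{\mu(u)}\,(j-g),\qquad f=\Theta''(u)\sqrt{\mu(u)}\,\nabla u\cdot(j-g).
\]
If the subscript $\eps$ denotes mollification in space, it follows that
\begin{align}\label{moll}
\frac12\norm{\nabla w_\eps(T)}^2-\frac12\norm{\nabla w_\eps(0)}^2=-\int_QF_\eps\cdot\nabla\Delta w_\eps-\int_Qf_\eps\,\Delta w_\eps .
\end{align}

We first let $\eps\to0$ with $\sigma$ fixed. By \eqref{B} and \eqref{R} we have $w\in L^\infty(0,T;H^1)\cap L^2(0,T;H^3)$, so $\Delta w\in L^3(Q)$ by \eqref{GN}. Also $\one_{A_\sigma}\nabla u\in L^6(Q)$, so $f\in L^{3/2}(Q)$. Hence the last integral in \eqref{moll} converges.

For the other integral let $\omega=(1+|u|)^n$. Then $\omega^{-1/2}F$ and $\omega^{1/2}\nabla\Delta w$ belong to $L^2(Q)$. The functions $u(t)$ are bounded in $H^1\subset\mathrm{BMO}$. So the mean of $|u-u_D|^n$ over any disc $D$ is uniformly bounded, where $u_D$ is the mean of $u(t)$ over $D$. Since
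\[
\omega^{\pm1}\le(1+|u_D|)^{\pm n}(1+|u-u_D|)^n ,
\]
the product of the means of $\omega$ and $\omega^{-1}$ over $D$ is bounded. That is, $\omega(t)$ and $\omega(t)^{-1}$ are $A_2$ weights, uniformly in $t$. The maximal operator is bounded on $L^2$ with respect to any $A_2$ weight, with a norm controlled by the $A_2$ constant \cite{Muck}. It dominates the mollifications, and so the first integral in \eqref{moll} converges by dominated convergence. Thus \eqref{moll} holds with the subscripts $\eps$ removed.

Now we let $\sigma\to0$. By \eqref{ident} and \eqref{R},
\[
\big|F\cdot\nabla\Delta w-\Theta'(u)^2\,j\cdot(j-g)\big|+|f\Delta w|\le C\one_{A_\sigma}|j-g|\,B^{1/2}.
\]
The right-hand side tends to zero in $L^1(Q)$ by \eqref{B}, and $\Theta'(u)\to\one_P$ boundedly. For $t\in\{0,T\}$ we have $\nabla w(t)\to\nabla u(t)$ in $L^2$, since $\nabla u(t)=0$ a.e.\ on $\{u(t)\in\pd J\}$. This proves \eqref{energy}.

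As a consequence, the constant part $\delta$ of the mobility dissipates no energy in the limit:
\begin{align}\label{key}
\delta\int_Q|\nabla\Delta u_\delta|^2\to0 .
\end{align}
Indeed, we integrate \eqref{energyd} in time and use the weak lower semicontinuity of $\norm{\nabla u_\delta(T)}$. As $g=0$ outside $P$, \eqref{energy} then gives
\[
\limsup_{\delta\to0}\int_Q|j_\delta|^2\le\int_P|j|^2 .
\]
On the other hand, $(1-\delta/m_\delta(u_\delta))^{1/2}$ lies in $[0,1]$ and tends to $1$ a.e.\ in $P$. Its product with $j_\delta$ therefore converges weakly to $j$ in $L^2(P)$, whence
\[
\liminf_{\delta\to0}\int_Q\big(m_\delta(u_\delta)-\delta\big)|\nabla\Delta u_\delta|^2\ge\int_P|j|^2 .
\]
Subtracting the two inequalities yields \eqref{key}.

\subsection{The pointwise bound}

In the next lemma the equation is only required to hold where $z>0$. Truncation produces quadratic error terms of critical size. As in Wente's inequality \cite{Wente}, they nevertheless give rise to a bounded function. To see this we use a norm of Chemin--Lerner type \cite{CL}.

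\begin{lem}\label{lem:trap}
Let $S\le1$, and let $z$ and the vector field $q$ be smooth on $\Omega\times[0,S]$. Suppose that $z(0)\le0$, that $\norm{\nabla z(s)}+\norm{q(s)}\le M$ for all $s$, and that
\[
\pd_sz+\Delta^2z=\dv q\quad\text{in }\{z>0\}.
\]
Then for every $\sigma>0$
\[
\sup_{\Omega\times[0,S]}z\le3\sigma+C(\sigma,M)\,\kappa,\qquad \kappa:=S^{1/2}+\int_0^S\norm{\nabla\Delta z}^2\,ds .
\]
\end{lem}

\begin{proof}
Constants may depend on $\sigma$ and $M$. Let $\phi_1$ be smooth and nondecreasing, with $\phi_1(r)=0$ for $r\le\sigma/2$ and $\phi_1(r)=r$ for $r\ge\sigma$. Put
\[
\phi(r)=3\phi_1(r/3),\qquad V=\phi_1(z),\qquad W=\phi(V).
\]
Then $V(0)=W(0)=0$ and $z\le3\sigma+W$. So it suffices to show that $\norm{W(s)}_\infty\le C\kappa$.

We first prove that
\begin{align}\label{N}
\NN:=\sum_k|k|^2\sup_{s\le S}|\hat V_k(s)|^2+\int_0^S\norm{\nabla\Delta V}^2\,ds\le C\kappa .
\end{align}
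We have $\norm{\nabla V}\le C$, and by the chain rule and \eqref{GN},
\[
\norm{\nabla\Delta V}\le C\big(\norm{\nabla\Delta z}+\norm{\nabla z}_6\norm{D^2z}_3+\norm{\nabla z}_6^3\big)\le C\norm{\nabla\Delta z}.
\]
This bounds the integral in \eqref{N}. Using \eqref{GN} again, it also gives $\norm{\Delta V}\,\norm{\nabla z}_\infty\le C\norm{\nabla\Delta z}$. With $h=\nabla\Delta z-q$, the equation implies
\[
\pd_sV=-\dv\big(\phi_1'(z)h\big)+\phi_1''(z)\nabla z\cdot h\quad\text{in }\Omega\times[0,S].
\]
We use $\sup_s|\hat V_k|^2\le2\int_0^S|\hat V_k||\pd_s\hat V_k|\,ds$, multiply by $|k|^2$ and sum over $k$. By the Cauchy--Schwarz inequality, the sum in \eqref{N} is at most
\[
C\int_0^S\big(\norm{\nabla\Delta V}+\norm{\Delta V}\,\norm{\nabla z}_\infty\big)\norm{h}\,ds\le C\int_0^S\norm{\nabla\Delta z}\,\norm{h}\,ds\le C\kappa .
\]
This proves \eqref{N}.

For $\beta\in\{\frac12,1\}$ let $[V]_\beta^2=\sum_k|k|^{2+2\beta}|\hat V_k|^2$. For each $k\ne0$, splitting the integral at $\tau=|k|^{-4}$ shows that
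\[
\int_0^s\tau^{\beta/2-1}|k|^{2+2\beta}|\hat V_k(s-\tau)|^2\,d\tau\le C|k|^2\sup_{[0,S]}|\hat V_k|^2+|k|^6\int_0^S|\hat V_k|^2 .
\]
Summation over $k$ gives
\begin{align}\label{hardy}
\int_0^s\tau^{\beta/2-1}[V(s-\tau)]_\beta^2\,d\tau\le C\NN\qquad\text{for all }s\le S .
\end{align}

The derivatives of $\phi$ are supported in $[\frac32\sigma,\infty)$, and $V=z$ on $\{V>\sigma\}$. Hence, with these derivatives evaluated at $V$,
\begin{align*}
\pd_sW+\Delta^2W={}&\Delta\big(\phi''|\nabla V|^2\big)+2\dv\big(\phi''\Delta V\,\nabla V\big)-\Delta V\big(\phi''\Delta V+\phi'''|\nabla V|^2\big)\\
&+\dv(\phi'q)-\phi''\nabla V\cdot q
\end{align*}
in all of $\Omega\times[0,S]$. Let $K_\tau=(2\pi)^{-2}\sum_ke^{-\tau|k|^4+ik\cdot x}$ be the kernel of $e^{-\tau\Delta^2}$. For $\tau\le1$ the Hausdorff--Young inequality gives
\[
\norm{\Delta K_\tau}\le C\tau^{-3/4},\qquad\norm{\nabla K_\tau}_4\le C\tau^{-5/8},\qquad\norm{K_\tau}_\infty+\norm{\nabla K_\tau}\le C\tau^{-1/2}.
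\]
Furthermore $\norm{\nabla V}_4\le C[V]_{1/2}$ by the Sobolev embedding, and $\norm{\nabla V}_4^2+\norm{\Delta V}\le C[V]_1$ by \eqref{GN}. We estimate the terms in Duhamel's formula in the order in which they appear above. With $V$ evaluated at $s-\tau$, this yields
\[
\norm{W(s)}_\infty\le C\int_0^s\Big(\tau^{-3/4}[V]_{1/2}^2+\tau^{-5/8}[V]_1[V]_{1/2}+\tau^{-1/2}[V]_1^2+\tau^{-1/2}\Big)\,d\tau .
\]
The second term is bounded by the sum of the first and the third. So \eqref{hardy} and \eqref{N} give $\norm{W(s)}_\infty\le C(\NN+S^{1/2})\le C\kappa$.
\end{proof}

We apply the lemma with $S=\delta T$. If $J=(b,\infty)$, we take $z(s)=b-u_\delta(s/\delta)$. If $J=(-\ell,\ell)$, we take the two functions $z(s)=\pm u_\delta(s/\delta)-\ell$. In each case $z(0)\le0$, and $m_\delta(u_\delta)=\delta$ on $\{z>0\}$. Thus $z$ satisfies the equation of the lemma with $q=\psi(u_\delta)\nabla z$. By \eqref{est1}, $M$ can be chosen independently of $\delta$, and by \eqref{key}
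\[
\kappa=(\delta T)^{1/2}+\delta\int_Q|\nabla\Delta u_\delta|^2\to0 .
\]
Hence $\limsup_{\delta\to0}\sup_Q\dist(u_\delta,J)\le3\sigma$ for every $\sigma>0$. This is the limit asserted in Theorem~\ref{thm:2}.

\subsection{Global solvability for fixed $\delta$}\label{sec:exist}

Here constants may depend on $\delta$, and we write $u,m$ for $u_\delta,m_\delta$. Problem \eqref{eqd} is quasilinear and parabolic. We use the standard theory \cite{Amann}, in the pair of spaces $H^3\subset H^{-1}$ and with coefficients depending on $u\in H^{3/2}\subset C^0$. It provides a unique maximal smooth solution, which is global if $\norm{u}_{H^2}$ stays bounded on bounded time intervals. We obtain this bound from a logarithmic Gronwall argument; a related argument is used in \cite{CGGG}.

Estimate \eqref{est1} holds up to any finite time within the interval of existence, so $D:=\norm{j_\delta}^2$ is integrable there. Let $y=e+\norm{\Delta u}^2$ and $Z=\norm{\Delta^2u}^2$. Our hypotheses give $|m'|\le Cm$ and
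\[
|\dv(m\psi\nabla u)|\le C\sqrt m\,\big(|\Delta u|+|\nabla u|^2\big).
\]
Multiplying \eqref{eqd} by $\Delta^2u$ and using Young's inequality and \eqref{GN}, we get
\begin{align}\label{H2}
y'+\int_\Omega m|\Delta^2u|^2\le C\norm{\nabla u}_\infty^2D+Cy .
\end{align}
The Brezis--Gallouet inequality \cite{BG} gives $\norm{\nabla u}_\infty^2\le Cy\log(e+Z)$. Hence
\[
y'+\delta Z\le CDy\log(e+Z)+Cy .
\]
If $Z\le y^{2n+6}$, then $\log(e+Z)\le C\log y$. Otherwise we use
\[
D\le\norm{m(u)}_\infty\norm{\nabla\Delta u}^2\le Cy^{(n+1)/2}Z^{1/2}.
\]
It gives $Dy\le CZ^{3/4}$, and so $CDy\log(e+Z)\le\delta Z+C$. In both cases $y'\le C(1+D)\,y\log y$. Therefore $y$ is bounded on bounded time intervals, and the proof of Theorem~\ref{thm:2} is complete.

\section{Construction of the mobility}\label{sec:constr}

We now prove Theorem~\ref{thm:1}. Let $\KK_k$ be the set of all $u_0\in C^\infty(\Omega)$ with $\norm{u_0}_{H^2}\le k$ and with values in $I_{1/k}$. Every admissible datum belongs to $\KK_k$ for all large $k$.

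\subsection{The inductive step}

Starting from $m_0$ and $a_0=a$, we construct numbers $0<a_k\le a_{k-1}/4$ and functions $m_k\in C^\infty(I)$ such that
\begin{enumerate}[label=$(\alph*)$]
\item $0<m_k\le m_0$ in $I$, and $m_k=m_{k-1}$ in $I_{a_{k-1}}$;
\item for every $u_0\in\KK_k$, equation \eqref{eq} with mobility $m_k$ has a smooth solution on $[0,k]$ with initial value $u_0$ and with values in $I_{a_k}$.
\end{enumerate}
Suppose that $m_{k-1}$ and $a_{k-1}$ are given. Let
\[
b=\tfrac12\min\{a_{k-1},1/k\},\qquad a_k=b/2,\qquad J=I_b,
\]
and let $\varrho$ be associated with $J$ as in \eqref{B1}. Choose a continuous function $\vartheta:\R\to[0,1]$ that vanishes outside $J$ and is smooth and positive in $J$, with $\vartheta=\varrho^2$ in $J$ near $\pd J$ and $\vartheta=1$ in $I_{2b}$. For $0<\delta<\inf_{I_{b/4}}m_{k-1}$ define in $J$
\[
\mu=\vartheta\,m_{k-1},\qquad \widetilde m_\delta=\delta+\zeta(\varrho/\delta)\,\vartheta\,(m_{k-1}-\delta),
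\]
and set $\mu=0$ and $\widetilde m_\delta=\delta$ outside $J$. Let $\psi\in C^\infty(\R)$ agree with $\Psi''$ in $I_{b/2}$ and vanish outside $I_{b/4}$.

Then $\mu$, $\widetilde m_\delta$, $\psi$ and $\KK_k$ satisfy \eqref{B1}--\eqref{B4}. Moreover $\widetilde m_\delta\le m_{k-1}$ in $I_{b/4}$, and for small $\delta$ we have $\widetilde m_\delta=m_{k-1}$ in $I_{2b}\supset I_{a_{k-1}}$. By Theorem~\ref{thm:2} with $T=k$, we can fix $\delta$ so small that, in addition, all solutions of \eqref{eqd} with mobility $\widetilde m_\delta$ and data in $\KK_k$ take values in $I_{b/2}$ up to time $k$.

Let $m_k\in C^\infty(I)$ be any function with $0<m_k\le m_0$ that agrees with $\widetilde m_\delta$ in $I_{b/2}$. Such a function exists because $\widetilde m_\delta=\delta<m_0$ in $I_{b/4}\setminus J$. In $I_{b/2}$ the coefficients of \eqref{eqd} are those of \eqref{eq} with mobility $m_k$. So $(a)$ and $(b)$ hold.

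Suppose that \eqref{A1} holds and that $m_0$ and $m_{k-1}$ are nondecreasing. If we choose $\vartheta$ nondecreasing, then $\widetilde m_\delta$ is nondecreasing, and its continuation $m_k$ to $(0,b/2]$ can be chosen nondecreasing too.

\subsection{Conclusion}

Define $m:=m_k$ in $I_{a_k}$. By $(a)$ and $a_k\to0$, this is a well-defined smooth function on $I$ with $0<m\le m_0$ and $m=m_0$ in $I_a$. It is nondecreasing in the situation of $(i)$.

Let $u_0$ be smooth with values in $I$. For all large $k$, $(b)$ gives a solution on $[0,k]$ with values in $I_{a_k}$, and this solution solves \eqref{eq} with mobility $m$. On a compact time interval, any smooth solution with values in $I$ has its range in a compact subset of $I$. The equation is uniformly parabolic there, so the solution is unique \cite{Amann}. Hence the solutions on $[0,k]$ fit together to form the unique global solution.

It remains to prove $(ii)$. Let $\Psi=0$ and let $\overline u>0$ be the mean of $u_0$. The computation leading to \eqref{entropy} shows that $\int_0^\infty\norm{\Delta u}^2\,dt<\infty$. So $y:=\norm{\Delta u}^2$ takes arbitrarily small values. As long as $|u-\overline u|\le\overline u/2$, multiplication by $\Delta^2u$ gives, as in \eqref{H2},
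\[
y'+c\norm{\Delta^2u}^2\le C\norm{\nabla u}_\infty^2\norm{\nabla\Delta u}^2\le Cy\norm{\Delta^2u}^2 ,
\]
where $c$ and $C$ depend only on $m$ and $\overline u$. We also have $\norm{u-\overline u}_\infty^2\le Cy$ and $y\le\norm{\Delta^2u}^2$. Consequently, from a time at which $y$ is small enough, $y$ decays exponentially and $u\ge\overline u/2$ for all later times. Up to that time $u$ is continuous and positive on a compact set. This proves $(ii)$, and with it Theorem~\ref{thm:1}.

\begin{remark}
If monotonicity is not required, the modification can be confined to very thin bands. Theorem~\ref{thm:2} keeps the solutions in an arbitrarily small neighbourhood of $J$. Under \eqref{A1}, given $\eps_k\in(0,\frac12)$, we may therefore take $\vartheta=1$ on $[(1+\eps_k)b,\infty)$ and let $m_k$ return to $m_0$ below $(1-\eps_k)b$. For every $\eps>0$ this yields a positivity preserving mobility with $\int_{\{m\ne m_0\}}s^{-1}\,ds<\eps$.
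\end{remark}

\begin{thebibliography}{99}

\bibitem{Amann} H.~Amann, Nonhomogeneous linear and quasilinear elliptic and parabolic boundary value problems, in \emph{Function Spaces, Differential Operators and Nonlinear Analysis}, Teubner-Texte Math.\ 133 (1993), 9--126.

\bibitem{BBD} E.~Beretta, M.~Bertsch and R.~Dal Passo, Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation, \emph{Arch.\ Rational Mech.\ Anal.} 129 (1995), 175--200.

\bibitem{Bernis} F.~Bernis, Integral inequalities with applications to nonlinear degenerate parabolic equations, in \emph{Nonlinear Problems in Applied Mathematics}, SIAM (1996), 57--65.

\bibitem{BF} F.~Bernis and A.~Friedman, Higher order nonlinear degenerate parabolic equations, \emph{J.\ Differential Equations} 83 (1990), 179--206.

\bibitem{BBDK} A.~L.~Bertozzi, M.~P.~Brenner, T.~F.~Dupont and L.~P.~Kadanoff, Singularities and similarities in interface flows, in \emph{Trends and Perspectives in Applied Mathematics}, Springer (1994), 155--208.

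\bibitem{BDGG} M.~Bertsch, R.~Dal Passo, H.~Garcke and G.~Gr\"un, The thin viscous flow equation in higher space dimensions, \emph{Adv.\ Differential Equations} 3 (1998), 417--440.

\bibitem{BG} H.~Brezis and T.~Gallouet, Nonlinear Schr\"odinger evolution equations, \emph{Nonlinear Anal.} 4 (1980), 677--681.

\bibitem{CL} J.-Y.~Chemin and N.~Lerner, Flot de champs de vecteurs non lipschitziens et \'equations de Navier--Stokes, \emph{J.\ Differential Equations} 121 (1995), 314--328.

\bibitem{CGGG} M.~Conti, P.~Galimberti, S.~Gatti and A.~Giorgini, New results for the Cahn--Hilliard equation with non-degenerate mobility: well-posedness and longtime behavior, arXiv:2410.22234.

\bibitem{CFM} F.~Cornalba, J.~Fischer and E.~Maringov\'a Kokavcov\'a, H\"older continuity of weak solutions to the thin-film equation in $d=2$, preprint.

\bibitem{DGG} R.~Dal Passo, H.~Garcke and G.~Gr\"un, On a fourth-order degenerate parabolic equation: global entropy estimates, existence, and qualitative behavior of solutions, \emph{SIAM J.\ Math.\ Anal.} 29 (1998), 321--342.

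\bibitem{EG} C.~M.~Elliott and H.~Garcke, On the Cahn--Hilliard equation with degenerate mobility, \emph{SIAM J.\ Math.\ Anal.} 27 (1996), 404--423.

\bibitem{GGU} L.~Giacomelli, G.~Gr\"un and J.~Utley, Integral inequalities for the thin-film equation in multiple space dimension: improvements and applications, preprint, cvgmt.sns.it.

\bibitem{Gr95} G.~Gr\"un, Degenerate parabolic differential equations of fourth order and a plasticity model with non-local hardening, \emph{Z.\ Anal.\ Anwend.} 14 (1995), 541--574.

\bibitem{Gr01} G.~Gr\"un, On Bernis' interpolation inequalities in multiple space dimensions, \emph{Z.\ Anal.\ Anwend.} 20 (2001), 987--998.

\bibitem{HJ1} B.~Hilder and J.~Jansen, Positivity of solutions to the thin-film equation for $n\ge\frac{87}{38}$, arXiv:2612.22845.

\bibitem{HJ2} B.~Hilder and J.~Jansen, Finite-time rupture for the thin-film equation for $0<n<1$, arXiv:2612.11577.

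\bibitem{LV} P.-L.~Lions and C.~Villani, R\'egularit\'e optimale de racines carr\'ees, \emph{C.\ R.\ Acad.\ Sci.\ Paris S\'er.\ I} 321 (1995), 1537--1541.

\bibitem{Muck} B.~Muckenhoupt, Weighted norm inequalities for the Hardy maximal function, \emph{Trans.\ Amer.\ Math.\ Soc.} 165 (1972), 207--226.

\bibitem{ODB} A.~Oron, S.~H.~Davis and S.~G.~Bankoff, Long-scale evolution of thin liquid films, \emph{Rev.\ Modern Phys.} 69 (1997), 931--980.

\bibitem{SZ} G.~Schimperna and S.~Zelik, Existence of solutions and separation from singularities for a class of fourth order degenerate parabolic equations, \emph{Trans.\ Amer.\ Math.\ Soc.} 365 (2013), 3799--3829.

\bibitem{Wente} H.~C.~Wente, An existence theorem for surfaces of constant mean curvature, \emph{J.\ Math.\ Anal.\ Appl.} 26 (1969), 318--344.

\end{thebibliography}

\end{document}
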